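\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hi}{\mathbf H}
\newcommand{\eu}{\mathbf e}
\newcommand{\SL}{\widetilde{\mathrm{SL}_2(\R)}}
\newcommand{\PSL}{\mathrm{PSL}(2;\C)}
\newcommand{\Iso}{\mathrm{Iso}_e\SL}
\newcommand{\HV}{\mathrm{HV}}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\CHV}{\mathrm{CHV}}
\newcommand{\CSV}{\mathrm{CSV}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Growth of virtual volumes]{Cusp deformations, Euler operators,\\ and virtual volumes of 3-manifolds}
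\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the hyperbolic and the Seifert volume of representations grow in the finite covers of any closed oriented $3$-manifold $M$.

The hyperbolic volume, divided by the covering degree, converges to the simplicial volume of $M$ along every cofinal tower of regular covers. The largest Seifert volume of a cover of degree at most $d$ is zero, linear, cubic or exponential in $d$, and we characterize each case topologically. It is exponential whenever the simplicial volume is positive.

We also compute the covering Seifert volume of every graph manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented $3$-manifold, and let $G$ be $\PSL$ or $\Iso$, the motion group of hyperbolic or of Seifert geometry. A representation $\rho\colon\pi_1M\to G$ has a volume $\vol_G(M,\rho)$, obtained by pulling back the volume form of the geometry under an equivariant map and integrating. The suprema of $|\vol_G(M,\rho)|$ for the two groups are the \emph{hyperbolic volume} $\HV(M)$ and the \emph{Seifert volume} $\SV(M)$. Write $\|M\|$ for the Gromov norm and $\mu_3$ for the volume of the regular ideal tetrahedron. The following facts go back to Brooks--Goldman and Reznikov \cite{BG1,BG2,Re}; see \cite[Theorem 1.1 and Remark 1.2]{DLW}.

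\begin{theorem}\label{basic}
Let $M$ and $N$ be closed oriented $3$-manifolds.
\begin{enumerate}
\item $\HV(M)$ and $\SV(M)$ are finite, and $\HV(M)\le\mu_3\|M\|$.
\item If $M$ is hyperbolic then $\HV(M)$ is its volume. If $M$ supports the $\SL$ geometry then $\SV(M)$ is its volume. In the six other geometries $\SV(M)=0$.
\item A map $f\colon N\to M$ gives $\HV(N)\ge|\deg f|\,\HV(M)$, and likewise for $\SV$.
\end{enumerate}
\end{theorem}

For non-geometric manifolds these invariants may vanish unexpectedly, and they are not multiplicative under coverings. Extending \cite{DW}, Derbez, Liu and Wang showed that they become positive in a finite cover.

\begin{theorem}[{\cite[Theorem 1.6]{DLW}}]\label{old}
Let $M$ be closed, oriented, irreducible and non-geometric. If $M$ has a hyperbolic piece, then $\HV(M')>0$ for some finite cover $M'$. If $M$ has a Seifert piece, then $\SV(M')>0$ for some finite cover $M'$.
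\end{theorem}

Their construction gives no estimate, and they asked for one \cite[Section 8]{DLW}.

\begin{question}\label{Q}
How fast do $\HV$ and $\SV$ grow in the finite covers of $M$?
\end{question}

Following \cite[Section 6]{DLSW}, let $\CHV(M)$ and $\CSV(M)$ be the suprema of $\HV(M')/[M':M]$ and $\SV(M')/[M':M]$ over all finite covers $M'$. We also put
$$S_M(d)=\max\{\SV(M') : M'\text{ is a connected cover of }M,\ [M':M]\le d\}.$$

Here is what was known. Derbez, Liu, Sun and Wang \cite{DLSW} proved that $\CSV(M)=\infty$ if $\|M\|>0$, with no rate beyond superlinearity. They also suggested that the simplicial volume governs the growth of $\HV$. On the other hand, Kalfagianni, Marasinghe and Wong \cite{KMW} showed that $\HV(M)<\mu_3\|M\|$ whenever $M$ is a union of two hyperbolic knot exteriors. For graph manifolds, Derbez, Liu and Wang \cite{DLW2} proved that $\CSV$ is finite in the strictly diagonally dominant case. They computed it for a family with cyclic JSJ graph, where it is sometimes infinite, and asked which topological feature separates the two behaviors.

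We answer Question \ref{Q} for both geometries and for all $M$. Below, $\mathrm{sys}(M')$ is the length of a shortest noncontractible loop for the lifted metric.

\begin{theorem}\label{hyp}
Let $M$ be a closed oriented Riemannian $3$-manifold. There is a constant $C$ such that every regular finite cover $M'$ satisfies
$$\mu_3\|M\|-\frac{C}{\mathrm{sys}(M')^2}\ \le\ \frac{\HV(M')}{[M':M]}\ \le\ \mu_3\|M\|.$$
Hence the ratio tends to $\mu_3\|M\|$ along every tower of regular covers whose groups have trivial intersection, and $\CHV(M)=\mu_3\|M\|$.
\end{theorem}

A \emph{one-handed multitwist} of a closed oriented surface of genus at least $2$ is a nontrivial product of Dehn twists of the same handedness along disjoint essential curves, with repetitions allowed. We write $f\asymp g$ if $f/g$ lies between two positive constants for all large $d$.

\begin{theorem}\label{seif}
Let $M$ be a closed oriented prime $3$-manifold.
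\begin{enumerate}
\item If $M$ supports a geometry other than $\Hi^3$ and $\SL$, then $S_M=0$.
\item Suppose that $M$ supports the $\SL$ geometry, or that $M$ is a non-geometric graph manifold and no finite cover contains an embedded $\pi_1$-injective closed surface of genus at least $2$. Then $S_M(d)\asymp d$.
\item If $M$ is finitely covered by the mapping torus of a one-handed multitwist, then $S_M(d)\asymp d^3$.
\item In all other cases, and in particular if $\|M\|>0$, we have $\log S_M(d)\asymp d$.
\end{enumerate}
A connected sum has the fastest growth type that occurs among its prime summands.
\end{theorem}

Thus a non-geometric graph manifold has infinite covering Seifert volume exactly when it virtually contains an embedded essential surface of genus at least $2$. When the invariant is finite we can compute it. It is multiplicative under coverings, so it is enough to treat the \emph{tidy} graph manifolds of Section \ref{graph}. That section defines two symmetric matrices $H_\pm$, formed from the pieces of positive and of negative charge. The vectors $x_\pm$ list the absolute values of the Euler characteristics of the bases of these pieces.

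\begin{theorem}\label{csv}
A tidy graph manifold $M$ has finite covering Seifert volume if and only if no charge vanishes and both $H_+$ and $H_-$ are positive definite. In that case
$$\CSV(M)=4\pi^2\max\left\{\ip{x_+}{H_+^{-1}x_+},\ \ip{x_-}{H_-^{-1}x_-}\right\}.$$
\end{theorem}

We now describe the proofs. The construction in \cite{DLW} uses separable surfaces to surround the useful pieces by pieces of volume zero. For Theorem \ref{hyp} we cannot afford this loss, so we deform all hyperbolic pieces slightly and simultaneously. The deformations cannot agree along a common torus, because the two cusps induce opposite orientations on it. This is the obstruction used in \cite{KMW}. But the same sign makes the deformation spaces \emph{transverse}. We can therefore make the peripheral eigenvalues agree up to roots of unity close to $1$, and the discrepancy disappears in a finite cover. No surface separability is needed.

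The exponential upper bound in Theorem \ref{seif} adapts Guth's estimate for Hopf invariants of maps to surfaces \cite{Gu}. That paper also has exponential examples, though they are not covers of one manifold. For graph manifolds we start from the volume formula of \cite{DLW2}. We realize in finite covers, with control of the degree, a matrix-valued version of the reductions of Neumann \cite{Ne}; compare the difference equation surveyed in \cite{BS} and the virtual existence theorem of \cite{DLW2}. A null vector of a reduction is then spread along a chain of $n$ copies, doubling at each step. Sun's virtual domination theorem \cite{Su} transfers the result to manifolds with $\|M\|>0$.

Section \ref{prelim} fixes notation, and Section \ref{sec-hyp} proves Theorem \ref{hyp}. The remaining sections concern the Seifert volume and are independent of Section \ref{sec-hyp}.

\section{Preliminaries}\label{prelim}

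Manifolds and covers are connected unless we say otherwise.

\subsection{Volumes, summands and covers}
The number $\mu_3\|M\|$ is the total volume of the hyperbolic pieces of the prime summands of $M$. A hyperbolic piece $W$ has volume $\mathrm{Vol}(W)=\mu_3\|W,\partial W\|$; see \cite{Th,So}.

The volume of a representation of a connected sum is the sum of the volumes of its restrictions. So $\SV$ is subadditive under connected sum. Since complex conjugation changes the sign of the hyperbolic volume, $\HV$ is additive. A cover of degree $d$ of a connected sum is a connected sum of copies of $S^2\times S^1$ and of covers of the summands, and the degrees over each summand add up to $d$.

\begin{lemma}\label{transfer}
If there is a map $N\to M$ of nonzero degree, then $S_N(d)\ge S_M(d)$. If it is a covering of degree $k$, then also $S_N(d)\le S_M(kd)$ and $\CSV(N)=k\,\CSV(M)$.
\end{lemma}

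\begin{proof}
Pull a cover $M'$ of $M$ back to $N$. Some component maps to $M'$ with nonzero degree, and it covers $N$ with degree at most $[M':M]$. Theorem \ref{basic}(3) gives the first claim. For the rest, covers of $N$ are covers of $M$, and $\SV(M')/[M':M]$ does not decrease on passing to a further cover.
\end{proof}

In particular, the growth types in Theorem \ref{seif} are commensurability invariants.

\subsection{Graph manifolds}\label{graph}
A closed oriented non-geometric graph manifold $M$ is \emph{tidy} if each JSJ torus is adjacent to two distinct pieces, and each piece is a product $J_v=\Sigma_v\times S^1$ with $\Sigma_v$ orientable of genus $g_v\ge2$. Every non-geometric graph manifold has a tidy finite cover \cite[Lemma 2.1]{KL}, \cite[Lemma 2.1]{DLW}. Finite covers of tidy manifolds are tidy.

Let $V$ be the vertex set of the JSJ graph, and put $x_v=-\chi(\Sigma_v)$. Orient $\Sigma_v$ and the fiber $f_v$ so that $J_v$ has the product orientation. Let $e\colon v\to w$ be an oriented edge, with torus $T_e$, and let $s_e=\partial\Sigma_v\cap T_e$. In $H_1(T_e)$ write
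$$f_w=a_ef_v+b_es_e .$$
The integer $b_e\ne0$ is the intersection number $f_w\cdot f_v$ in $\partial J_v$, and it does not depend on the orientation of $e$. The \emph{charge} of $v$ is $k_v=\sum_{e\colon v\to w}a_e/b_e$. Reversing the orientation of $M$ changes the signs of all $k_v$ and $b_e$.

For $\xi\in\R^V$ let $\xi_e\in H^1(T_e;\R)$ take the values $\xi_v,\xi_w$ on $f_v,f_w$. The \emph{Euler operator} of \cite{DLW2} is the symmetric operator
\begin{equation}\label{euler}
(\eu\xi)_v=k_v\xi_v-\sum_{e\colon v\to w}\frac{\xi_w}{b_e}=-\sum_{e\colon v\to w}\xi_e(s_e).
\end{equation}

Let $V_\pm=\{v:\pm k_v>0\}$, and let $x_\pm$ be the restriction of $x$ to $V_\pm$. Let $H_\pm$ be the matrix indexed by $V_\pm$ with diagonal entries $|k_v|$ and off-diagonal entries $-\sum_{e\colon v\to w}1/|b_e|$. An empty matrix counts as positive definite and contributes $0$ in Theorem \ref{csv}.

\begin{definition}
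A tidy manifold is \emph{definite} if $V=V_+\cup V_-$ and both $H_\pm$ are positive definite. It is \emph{critical} if $V=V_+$ or $V=V_-$, and the corresponding matrix is positive semidefinite and singular. Otherwise it is \emph{supercritical}.
\end{definition}

In this language Neumann's criterion reads as follows.

\begin{theorem}[{\cite[Theorem 2.1]{Ne}}]\label{neumann}
A tidy manifold has a finite cover containing an embedded $\pi_1$-injective closed surface of negative Euler characteristic if and only if it is not definite.
\end{theorem}

Let $M'\to M$ be a cover of degree $d$, with the induced orientations of fibers. We write $v',w',e'$ for vertices and edges lying over $v,w,e$. Let $D_{v'}$, $m_{v'}$ and $d_{e'}$ be the covering degrees of the piece, the fiber and the torus. For fixed $v'$ and $e$, the $d_{e'}$ of the edges at $v'$ over $e$ add up to $D_{v'}$. We have the standard formulas
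\begin{equation}\label{cover}
x_{v'}=\frac{D_{v'}x_v}{m_{v'}},\qquad \frac1{b_{e'}}=\frac{d_{e'}}{m_{v'}m_{w'}b_e},\qquad k_{v'}=\frac{D_{v'}k_v}{m_{v'}^2}.
\end{equation}
The first two are degree counts. For the third, let $\zeta\in H^1(\partial J_v;\R)$ be $1$ on $f_v$ and $0$ on the adjacent fibers, so that $k_v=-\zeta(\partial\Sigma_v)$. It pulls back to $m_{v'}\zeta'$, where $\zeta'$ is the analogous class for $J_{v'}$. The preimage of $\Sigma_v$ is homologous to $m_{v'}\Sigma_{v'}$ modulo vertical annuli and tori, on whose boundaries $\zeta'$ vanishes. Its boundary projects to $D_{v'}\partial\Sigma_v$. Hence $m_{v'}^2k_{v'}=D_{v'}k_v$.

\subsection{Seifert volume of graph manifolds}
We write $\Iso=\R\times_\Z\SL$, where $\Z$ is the center of $\SL$. Volumes are normalized so that the unit tangent bundle of a closed hyperbolic surface $F$ has volume $4\pi^2|\chi(F)|$. The \emph{essential winding number} of an element $(r,g)$ is $r$ plus the translation number of $g$. On the center $\R$ it is the identity.

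\begin{theorem}[{\cite[Section 5]{DLW2}}]\label{formula}
Let $M$ be tidy and let $\rho\colon\pi_1M\to\Iso$ be a representation. Let $\xi_v$ be the essential winding number of $\rho(f_v)$. Then
$$|\vol(M,\rho)|=4\pi^2|\ip{\xi}{\eu\xi}|,\qquad |(\eu\xi)_v|\le x_v\quad\text{for all }v\in V.$$
\end{theorem}

The JSJ graph is assumed simplicial in \cite{DLW2}. The statement above follows by passing to a finite simplicial cover of the graph, which multiplies both sides of the equality by the degree.

For a cover $M'$ of degree $d$ with vertex set $V'$, consider the quadratic form
\begin{equation}\label{Qform}
Q(\eta)=\sum_{v'}D_{v'}k_v\,\eta_{v'}^2-2\sum_{e'}\frac{d_{e'}}{b_e}\,\eta_{v'}\eta_{w'},\qquad\eta\in\R^{V'}.
\end{equation}
The second sum is over unoriented edges $e'$, with ends $v',w'$. Let $Q(\cdot,\cdot)$ be the associated bilinear form and $\delta_{v'}$ the coordinate vectors. Apply Theorem \ref{formula} to $M'$, substitute $\xi_{v'}=m_{v'}\eta_{v'}$, and use \eqref{cover}. We find that every representation of $\pi_1M'$ gives a vector $\eta$ with
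\begin{equation}\label{MW}
|\vol(M',\rho)|=4\pi^2|Q(\eta)|,\qquad|Q(\eta,\delta_{v'})|\le D_{v'}x_v .
\end{equation}

\section{Cusp deformations and hyperbolic volume}\label{sec-hyp}

\subsection{Framed representations}
We use a cochain version of the volume of representations of cusped manifolds; compare \cite{Fr}. Let $W$ be a compact oriented $3$-manifold whose boundary is a possibly empty union of incompressible tori. A \emph{framed representation} is a representation $\rho\colon\pi_1W\to\PSL$ together with an equivariant choice of a point of $\partial\Hi^3$ for each boundary plane of the universal cover $\widetilde W$.

Choose an equivariant map of sets $\phi\colon\widetilde W\to\Hi^3\cup\partial\Hi^3$ that sends each boundary plane to its point. Assign to a singular $3$-simplex of $W$ the signed volume of the geodesic simplex spanned by the $\phi$-images of the vertices of a lift. This is a cocycle, bounded by $\mu_3$, which vanishes on $\partial W$. By the prism formula, another choice of $\phi$ changes it by the coboundary of a cochain vanishing on $\partial W$. We define $\vol(W,\rho)$ to be its value on $[W,\partial W]$. For closed $W$ this is the usual volume.

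\begin{lemma}\label{framed}
The volume of framed representations has the following properties.
\begin{enumerate}
\item It is multiplicative under finite covers. It vanishes if $\rho$ fixes $\infty$ and all framing points are $\infty$.
\item If $W$ is hyperbolic then $\vol(W,\rho)\le\mathrm{Vol}(W)$. Equality holds for the holonomy of the complete structure, framed by its parabolic fixed points.
\item It is a smooth function on any smooth family of framed representations.
\item Let a closed manifold $M$ be cut along incompressible tori into pieces $W$, with framed representations $\rho_W$. Suppose that on each torus the two pairs (representation, framing point) are conjugate. Then some representation of $\pi_1M$ has volume $\sum_W\vol(W,\rho_W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), lift $\phi$ in the first case and take it constant in the second. The inequality in (2) holds because the cocycle is bounded by $\mu_3$. For the complete structure, the straightened simplices of a triangulation cover the cusped manifold with degree one, which gives equality.

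For (3), use a triangulation in which $\partial W$ is a full subcomplex, and send the interior vertices into $\Hi^3$, depending smoothly on the parameter. A simplex with two boundary vertices has two equal ideal vertices, so its volume is zero. Every other simplex has at most one ideal vertex, and its signed volume is smooth in the vertices. Indeed, if the ideal vertex is $\infty$ in the upper half-space with coordinates $(X,Y,h)$, the volume is, up to sign, the integral of $dX\wedge dY/2h^2$ over the compact opposite face.

For (4), view each $\rho_W$ as a flat $\C P^1$-bundle with a flat section over $\partial W$. By hypothesis these data can be glued. Compute the volume of the resulting representation with a map $\phi$ that is given by the sections over the tori, and with a fundamental cycle that is a sum of relative cycles of the pieces.
\end{proof}

Move the framing point of a boundary torus $T$ to $\infty$. Then $\pi_1T$ acts on $\C$ by affine maps $\zeta\mapsto a(\gamma)\zeta+b(\gamma)$. The homomorphism $a\colon\pi_1T\to\C^*$ is independent of choices, and we call it the \emph{multiplier}. If $a$ is nontrivial, this abelian group has a fixed point in $\C$. It is then conjugate, by a translation, to $\zeta\mapsto a(\gamma)\zeta$. Thus:
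\begin{equation}\label{mult}
\text{framed representations of $\Z^2$ with the same nontrivial multiplier are conjugate.}
\end{equation}

For the complete structure we have $a=1$. The translation part is then a class $\tau\in H^1(T;\C)$, defined up to scale, which maps $\pi_1T$ isomorphically onto a lattice. We need Thurston's deformation theorem in the following form.

\begin{theorem}[{\cite[Section 5.8]{Th}, \cite[Lemma 4.1]{NZ}, \cite[Appendix B]{BP}}]\label{NZ}
Let $W$ be hyperbolic, with boundary tori $T_1,\dots,T_h$. There is a holomorphic family of framed representations $\rho_z$, for $z$ near $0$ in $\C^h$, such that $\rho_0$ is the complete structure and the multiplier of $\rho_z$ on $T_j$ is $\exp(z_j\tau_j(z))$. Here $\tau_j(z)\in H^1(T_j;\C)$ is holomorphic in $z$, and $\tau_j(0)$ is the translation class of the $j$th cusp.
\end{theorem}

\subsection{Transversality}
Let $M$ be closed, oriented, irreducible and non-geometric, with $\|M\|>0$. Let $\mathcal T$ be the set of JSJ tori that have a hyperbolic piece on at least one side. Cut $M$ along $\mathcal T$. To each resulting component $W$, with $h$ boundary tori, we attach an $h$-dimensional complex vector space $Z_W$ and a family of framed representations near its origin.

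If $W$ is hyperbolic, take $Z_W=\C^h$ and the family of Theorem \ref{NZ}, with the orientation induced from $M$. Otherwise, recall that the image of $H^1(W;\R)\to H^1(\partial W;\R)$ has dimension $h$, by Poincar\'e duality. Choose a subspace of $H^1(W;\R)$ that maps isomorphically onto this image, and let $Z_W$ be its complexification. For $z\in Z_W$ let $\rho_z(\gamma)$ be the map $\zeta\mapsto e^{z(\gamma)}\zeta$, with all framing points at $\infty$.

Put $Z=\bigoplus_WZ_W$, and label the two sides of each $T\in\mathcal T$ by $+$ and $-$. For small $z\in Z$ the two multipliers on $T$ are $\exp u_T^\pm(z)$. Here $u_T^\pm(z)\in H^1(T;\C)$ is $z_j\tau_j(z)$ on a hyperbolic side, and the restriction of $z$ on any other side. Define
$$\Phi(z)=\bigl(u_T^+(z)-u_T^-(z)\bigr)_{T\in\mathcal T}\in\bigoplus_{T\in\mathcal T}H^1(T;\C).$$

\begin{lemma}\label{transverse}
The map $\Phi$ is a local biholomorphism at $0$, and $\Phi(0)=0$.
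\end{lemma}

\begin{proof}
Both spaces have dimension $2|\mathcal T|$, so it suffices to show that $d\Phi_0$ is injective. Let $z$ be in its kernel. Then the derivatives of $u_T^+$ and $u_T^-$ in the direction $z$ have a common value $u_T$. Consider the real numbers
$$I_W=i\sum_{T\subset\partial W}\ip{u_T\smile\overline{u_T}}{[T]},$$
where $T$ is oriented as a boundary component of $W$. Each torus occurs twice, with opposite orientations, so $\sum_WI_W=0$.

If $W$ is not hyperbolic, the classes $u_T$ extend over $W$, so $I_W=0$. If $W$ is hyperbolic, then $u_{T_j}=z_j\tau_j(0)$ and
$$I_W=\pm2\sum_j|z_j|^2A_j,$$
where $A_j>0$ is the coarea of the lattice $\tau_j(0)(\pi_1T_j)$. The sign is the same for all cusps of all pieces, because all the hyperbolic structures are compatible with the orientation of $M$. So $z$ vanishes on the hyperbolic pieces. Every $T\in\mathcal T$ has a hyperbolic side, so all $u_T$ vanish. By the choice of $Z_W$, the other components of $z$ vanish as well.
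\end{proof}

\subsection{Gluing in a finite cover}
Fix a Euclidean norm on $H_1(T;\R)$ for each $T\in\mathcal T$. For a regular finite cover $M'$ put $\Lambda_T=\pi_1T\cap\pi_1M'$. Every elevation of $T$ is the cover corresponding to $\Lambda_T$.

\begin{proposition}\label{glue}
There is a constant $C$ with the following property. If $M'$ is a regular finite cover and all nonzero elements of all $\Lambda_T$ have norm at least $n>0$, then
$$\HV(M')/[M':M]\ge\mu_3\|M\|-C/n^2.$$
\end{proposition}

\begin{proof}
By enlarging $C$ we may assume that $n$ is large. Put $\Theta=\bigoplus_TH^1(T;\R)$, with the dual norm, and set $z(\theta)=\Phi^{-1}(2\pi i\theta)$ for small $\theta\in\Theta$.

Let $z_j$ run over the coordinates of $Z$ that belong to cusps of hyperbolic pieces. Then $z_j(\theta)=\ell_j(\theta)+O(|\theta|^2)$ with $\ell_j\colon\Theta\to\C$ real linear. No $\ell_j$ is zero, since $d\Phi_0$ is a complex isomorphism and $\Theta$ spans its target over $\C$. Choose a unit vector $\theta_0$ outside the kernels of all the $\ell_j$. There is $\varepsilon\in(0,1)$ such that
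\begin{equation}\label{cone}
z_j(\theta)\ne0\ \text{ for all }j,\quad\text{whenever }|\theta-s\theta_0|\le\varepsilon s\text{ and }0<s\le\varepsilon.
\end{equation}
We take $\varepsilon$ so small that, for these $\theta$, each $\tau_j(z(\theta))$ still maps $\pi_1T_j$ onto a lattice.

Let $\Lambda^*\subset\Theta$ consist of those $\theta$ with $\theta_T(\Lambda_T)\subset\Z$ for all $T$. A plane lattice with successive minima $\lambda_1\le\lambda_2$ and coarea $A$ satisfies $\lambda_1\lambda_2\le2A$. Its dual is a rotated copy scaled by $1/A$, so the dual has covering radius at most $\lambda_2/A\le2/\lambda_1$. Hence every point of $\Theta$ is within $C_1/n$ of $\Lambda^*$, where $C_1$ depends only on $|\mathcal T|$. Taking $s=C_1/(\varepsilon n)$, we find $\theta\in\Lambda^*$ as in \eqref{cone}. Put $z=z(\theta)$, so that $|z|=O(1/n)$.

Pull the framed representations $\rho_z$ back to all elevations of the pieces $W$ in $M'$. On an elevation of $T$ the two multipliers agree, because $u_T^+(z)-u_T^-(z)=2\pi i\theta_T$ maps $\Lambda_T$ into $2\pi i\Z$. They are nontrivial, because on a hyperbolic side $z_j\tau_j(z)$ maps $\Lambda_T$ onto a lattice of $\C$. By \eqref{mult} and Lemma \ref{framed}(1),(4), there is a representation of $\pi_1M'$ of volume
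$$[M':M]\sum_{W\text{ hyperbolic}}\vol(W,\rho_z).$$
By Lemma \ref{framed}(2),(3), this sum is a smooth function of $z$ that attains its maximum $\mu_3\|M\|$ at $z=0$. It is therefore $\mu_3\|M\|-O(|z|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
The upper bound is Theorem \ref{basic}(1). Let $M_j$ be the prime summands of $M$, and let $M_j'$ be the regular cover with group $\pi_1M_j\cap\pi_1M'$. By additivity under connected sum,
$$\frac{\HV(M')}{[M':M]}=\sum_j\frac{\HV(M_j')}{[M_j':M_j]},\qquad\|M\|=\sum_j\|M_j\|.$$
The $j$th ratio is exactly $\mu_3\|M_j\|$ if $M_j$ is hyperbolic or $\|M_j\|=0$. To the other summands we apply Proposition \ref{glue}. Their JSJ tori are $\pi_1$-injective in $M$, and an element of $\pi_1T$ of norm $r$ is represented by a loop of length $O(r)$. So we may take $n$ to be a fixed multiple of $\mathrm{sys}(M')$. This proves the lower bound.

Along a tower of regular covers whose groups have trivial intersection, the systole tends to infinity. Such towers exist by residual finiteness.
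\end{proof}

\section{Seifert volume and triangulations}

\begin{proposition}\label{upper}
If a closed oriented $3$-manifold $M$ has a simplicial triangulation with $t$ tetrahedra, then $\SV(M)\le3\pi^2t^23^t$. Consequently $S_M(d)\le e^{Cd}$ for some constant $C$.
\end{proposition}

\begin{proof}
The space $\SL$ is an $\R$-bundle over $\Hi^2$. It has an invariant connection form $\psi$ such that $d\psi$ is the pull-back of the area form $\omega$, and its volume form is $\pm\psi\wedge d\psi$.

Given $\rho$, choose an equivariant map $\bar D\colon\widetilde M\to\Hi^2$ that is straight on each simplex, using linear combinations in the hyperboloid model. The fibers are contractible, so $\bar D$ lifts to a piecewise smooth equivariant map $D$ into $\SL$. The form $\alpha=D^*\psi$ descends to $M$, and
$$d\alpha=\bar D^*\omega,\qquad|\vol(M,\rho)|=\Bigl|\int_M\alpha\wedge d\alpha\Bigr|.$$
The integral of $|d\alpha|$ over any triangle is at most $\pi$. Order the vertices of $M$. Let $\beta$ be the simplicial $1$-cochain obtained by integrating $\alpha$, and let $c=\delta\beta$. Then $|c|\le\pi$. We first show that
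\begin{equation}\label{cup}
\Bigl|\int_M\alpha\wedge d\alpha-\ip{\beta\smile c}{[M]}\Bigr|\le\pi^2t.
\end{equation}

For $p\in\Hi^2$ let $\lambda_p=(\cosh r-1)\,d\varphi$ in polar coordinates about $p$. This is a primitive of $\omega$ that vanishes along the geodesics through $p$. By Stokes' formula $\lambda_p-\lambda_q=dA_{p,q}$, where $A_{p,q}(y)$ is the signed area of the triangle $(p,q,y)$. Note that $|A_{p,q}|\le\pi$ and $A_{p,q}(q)=0$.

Let $\sigma$ be a simplex with vertices $v_0<v_1<\cdots$. Lift it to $\widetilde M$ and put $p_i=\bar D(v_i)$. On $\sigma$ we can write $\alpha=\bar D^*\lambda_{p_0}+dh_\sigma$ with $h_\sigma(v_0)=0$, and $h_\sigma$ does not depend on the lift. If $\sigma$ is a tetrahedron, then $\lambda_{p_0}\wedge\omega=0$ gives
$$\int_\sigma\alpha\wedge d\alpha=\int_{\partial\sigma}h_\sigma\,d\alpha.$$
On a face $\tau$ containing $v_0$ we have $h_\sigma=h_\tau$. On the face $\tau=[v_1v_2v_3]$ we have
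$$h_\sigma=h_\tau+\beta([v_0v_1])-A_{p_0,p_1}\circ\bar D,$$
since both sides have the same differential and the same value at $v_1$. Now sum over the fundamental cycle. The terms $\int_\tau h_\tau\,d\alpha$ cancel in pairs. The terms containing $\beta$ give the cup product. The last term contributes at most $\pi^2$ for each tetrahedron. This proves \eqref{cup}.

Since $c$ is exact, $\ip{\beta\smile c}{[M]}$ is unchanged if $\beta$ is replaced by any other solution of $\delta\beta=c$. This system has $2t$ equations, each with three nonzero coefficients, all equal to $\pm1$. Choose a maximal nonsingular minor and set the unknowns outside it to zero. Cramer's rule and Hadamard's inequality give a solution with $|\beta|\le2t\cdot\pi\cdot3^t$. Hence $|\vol(M,\rho)|\le2\pi^2t^23^t+\pi^2t$.

Finally, a cover of degree $d$ has a triangulation with $dt$ tetrahedra.
\end{proof}

\section{Virtual representations of graph manifolds}

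In this section $M$ is tidy.

\subsection{Representations that are central on the tori}

\begin{lemma}\label{central}
Suppose that $\xi\in\R^V$ and that each $(\eu\xi)_v$ is an integer of absolute value at most $2g_v-2$. Then $\SV(M)\ge4\pi^2|\ip{\xi}{\eu\xi}|$.
\end{lemma}

\begin{proof}
Represent each $\pi_1T_e$ in the center $\R$ of $\Iso$ by $\xi_e$. The group $\pi_1\Sigma_v$ has a presentation with one relation, $\prod_{i=1}^{g_v}[\alpha_i,\beta_i]\prod_es_e=1$. By \eqref{euler}, the representation extends over $J_v$ provided that the central element $(\eu\xi)_v$ is a product of $g_v$ commutators. This holds because every integer of absolute value at most $2g_v-2$ is the Euler number of a $\mathrm{PSL}_2(\R)$-representation of the closed surface group of genus $g_v$ \cite{Go}. The extensions agree on the tori, so they define a representation of $\pi_1M$. Apply Theorem \ref{formula}.
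\end{proof}

\subsection{Covers with prescribed Euler operator}

\begin{definition}
A \emph{reduction} of size $n$ is a family $C$ of rational $n\times n$ matrices $C_e$, indexed by the oriented edges. We require that reversing $e$ transposes $C_e$, and that each row of each $C_e$ has $\ell^1$-norm at most $1$. It defines a symmetric operator $A_C$ on $\bigoplus_{v\in V}\R^n$ by
$$(A_C\xi)_v=k_v\xi_v-\sum_{e\colon v\to w}\frac{C_e\xi_w}{|b_e|}.$$
\end{definition}

\begin{proposition}\label{realize}
Let $C$ be a reduction of size $n$, let $\xi\in\bigoplus_v\R^n$, and let $q$ be a positive integer. Suppose that the entries of all the $C_e$ and the coordinates of $A_C\xi$ lie in $\frac1q\Z$. Suppose also that the coordinates of $(A_C\xi)_v$ have absolute value at most $2g_v-2$. Then there is a cover $M'$ of degree at most $4qn$ with
$$\frac{\SV(M')}{[M':M]}\ge\frac{4\pi^2}{n}\,|\ip{\xi}{A_C\xi}|.$$
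\end{proposition}

\begin{proof}
Choose one orientation $e\colon v\to w$ of each edge. Let $B=\mathrm{sign}(b_e)\,qC_e$, an integer matrix. The matrix of absolute values of its entries has row and column sums at most $q$. By increasing entries one at a time, we find an integer matrix $R$ with $R_{ij}\ge|B_{ij}|$ whose row and column sums all equal $q$. Then
$$N_e=\begin{pmatrix}R+B&R-B\\R-B&R+B\end{pmatrix}$$
is a nonnegative integer matrix with row and column sums $2q$. It sends $(y,-y)$ to $(2By,-2By)$, and its transpose acts in the same way with $B^t$ in place of $B$.

Since $g_v>0$, there is a connected cyclic cover $\Sigma_v'\to\Sigma_v$ of degree $2q$ that is trivial over the boundary. Its genus satisfies $2g_v'-2=2q(2g_v-2)$. Take $2n$ copies of $\Sigma_v'\times S^1$ for each $v$. Each copy has $2q$ boundary tori over each adjacent $T_e$, all of degree one. Glue the $i$th copy over $v$ to the $j$th copy over $w$ along $(N_e)_{ij}$ of the tori over $T_e$. The result is a possibly disconnected cover of degree $4qn$. By \eqref{cover}, its charges are $2qk_v$ and its intersection numbers are $b_e$.

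Let $\eu'$ be its Euler operator, and put $\xi'=(\xi,-\xi)$. Then
$$\eu'\xi'=2q\,(A_C\xi,-A_C\xi),\qquad\ip{\xi'}{\eu'\xi'}=4q\,\ip{\xi}{A_C\xi}.$$
So Lemma \ref{central} applies to each component. The Seifert volumes of the components add up to at least $4\pi^2\cdot4q\,|\ip{\xi}{A_C\xi}|$, and their degrees add up to $4qn$. Take the component with the largest ratio.
\end{proof}

\subsection{Null vectors and exponential growth}
A vector $\xi\in\ker A_C$ is \emph{slack} if there are an edge $e\colon v\to w$ and an index $i$ such that $\xi_{v,i}\ne0$ and the $i$th row of $C_e$ has $\ell^1$-norm less than $1$.

\begin{lemma}\label{slack}
If $M$ is supercritical, then some reduction has a slack null vector.
\end{lemma}

\begin{proof}
If some $k_v$ is zero, take $n=1$, $C=0$ and $\xi=\delta_v$.

Otherwise, after reversing the orientation if necessary, $H_+$ is not positive definite. Choose a component of the subgraph spanned by $V_+$ on which it is not positive definite, and let $U$ be its vertex set. The Perron--Frobenius theorem gives a positive vector $(y_v)_{v\in U}$ and $t\in(0,1]$ with
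\begin{equation}\label{PF}
k_vy_v=t\sum_{e\colon v\to w,\ w\in U}\frac{y_w}{|b_e|}\qquad(v\in U).
\end{equation}
In what follows, $\xi_v=0$ for $v\notin U$, and $C_e=0$ unless both ends of $e$ lie in $U$.

Suppose that $t=1$. Then the block of $H_+$ on $U$ is positive semidefinite and singular. Since $M$ is not critical, $U\ne V$. Take $n=1$, $\xi=y$, and $C_e=1$ on the edges inside $U$. This is a null vector, and any edge leaving $U$ shows that it is slack.

Suppose that $t<1$. Choose positive rationals $\hat y_v$ close to $y_v$. For each unoriented edge inside $U$ choose a rational $p_e$ close to $t\,y_vy_w/|b_e|$. By \eqref{PF}, the rationals
$$\theta_v=\frac1{k_v\hat y_v^2}\sum_{e\colon v\to w,\ w\in U}p_e$$
are close to $1$. Choose a positive integer $N$ so that all $n_v=N\theta_v$ are integers, and put $n=\max n_v$. Let $\xi_v$ have its first $n_v$ coordinates equal to $\hat y_v$ and the others zero. Let $C_e$ be zero outside its upper left $n_v\times n_w$ block, and let all entries of that block be
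$$\frac{Np_e|b_e|}{\hat y_v\hat y_wn_vn_w}.$$
The nonzero rows have sum $p_e|b_e|/(\hat y_v\hat y_w\theta_v)$. This is close to $t$, hence less than $1$. For $i\le n_v$ we get
$$(A_C\xi)_{v,i}=k_v\hat y_v-\sum_e\frac{p_e}{\hat y_v\theta_v}=0,$$
and the other coordinates vanish trivially. So $\xi$ is a slack null vector.
\end{proof}

\begin{proposition}\label{exp}
If $M$ is supercritical, there is $c>0$ such that $S_M(d)\ge e^{cd}$ for all large $d$.
\end{proposition}

\begin{proof}
Let $C^0$ be a reduction of size $n_0$ with a slack null vector $\xi^0$, witnessed by $e\colon v\to w$ and $i$. Put $a=\xi^0_{v,i}$. Choose a rational $\varepsilon>0$ such that the $i$th row of $C^0_e$ has norm at most $1-3\varepsilon$, and put $\kappa=\varepsilon/|b_e|$.

For $n\ge2$ let $L$ be the $n\times n$ matrix with $1$ on the diagonal, $-2$ just below it, and $0$ elsewhere. Let $\delta_1,\dots,\delta_n$ be the standard basis of $\R^n$. The vector $p=(1,2,4,\dots,2^{n-1})$ satisfies $Lp=\delta_1$.

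We define a reduction $C$ of size $(n_0+1)n$, acting on $(\R^{n_0}\otimes\R^n)\oplus\R^n$. On every edge start with $(C^0\otimes I)\oplus0$. Then add to $C_e$ the block $\varepsilon L$, in the rows indexed by $\{i\}\times\{1,\dots,n\}$ and the columns of the last summand. Add the transposed block to the matrix of the reversed edge. The rows and columns of $L$ have norm at most $3$, so $C$ is a reduction.

Choose a sign, and let $u\in\R^n$ solve
$$\kappa a\,L^tu=k_wp\mp\delta_n.$$
Let $\xi$ have first component $\xi^0\otimes u$. Let its second component be $p$ at the vertex $w$ and zero at the other vertices. Since $A_{C^0}\xi^0=0$, the vector $A_C\xi$ is supported in two places:
\begin{itemize}
\item at $v$, in the rows $\{i\}\times\{1,\dots,n\}$, where it equals $-\kappa Lp=-\kappa\delta_1$;
\item at $w$, in the last summand, where it equals $k_wp-\kappa aL^tu=\pm\delta_n$.
\end{itemize}
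Therefore
$$\ip{\xi}{A_C\xi}=-\ip{\kappa aL^tu}{p}\pm\ip{p}{\delta_n}=-k_w|p|^2\pm2^n.$$
For one choice of sign, this has absolute value at least $2^n$.

The coordinates of $A_C\xi$ have absolute value at most $1$. They and the entries of $C$ have a common denominator $q$ independent of $n$. Proposition \ref{realize} now gives, for every $n\ge2$, a cover of degree at most $4q(n_0+1)n$ with Seifert volume at least $4\pi^22^n/((n_0+1)n)$.
\end{proof}

\section{Volume computation}

\subsection{Definite graph manifolds}

\begin{proposition}\label{linear}
If $M$ is tidy and definite, then $\CSV(M)=4\pi^2\max_\pm\ip{x_\pm}{H_\pm^{-1}x_\pm}$.
\end{proposition}

\begin{proof}
We begin with the upper bound. Let $M'$ have degree $d$, and let $\eta$ satisfy \eqref{MW}. Define $r_v\ge0$ by $d\,r_v^2=\sum_{v'}D_{v'}\eta_{v'}^2$, summing over the vertices above $v$. For each edge $e$ and each vertex $v$, the Cauchy--Schwarz inequality gives
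$$\sum_{e'\text{ over }e}d_{e'}|\eta_{v'}\eta_{w'}|\le d\,r_vr_w,\qquad\sum_{v'\text{ over }v}D_{v'}|\eta_{v'}|\le d\,r_v.$$
Let $\eta_\pm$ be the parts of $\eta$ over $V_\pm$, and $r_\pm$ the restrictions of $r$ to $V_\pm$. By \eqref{Qform} and \eqref{MW},
$$Q(\eta_+)\ge d\ip{r_+}{H_+r_+},\qquad Q(\eta_-)\le-d\ip{r_-}{H_-r_-}\le0,\qquad Q(\eta,\eta_+)\le d\ip{r_+}{x_+}.$$
Hence
\begin{align*}
Q(\eta)&=2Q(\eta,\eta_+)-Q(\eta_+)+Q(\eta_-)\\
&\le d\bigl(2\ip{r_+}{x_+}-\ip{r_+}{H_+r_+}\bigr)\le d\ip{x_+}{H_+^{-1}x_+}.
\end{align*}
Symmetrically, $-Q(\eta)\le d\ip{x_-}{H_-^{-1}x_-}$.

For the lower bound it suffices, by reversing orientation, to treat $H_+$. Put $y=H_+^{-1}x_+$, a rational vector. By \cite[Proposition 4.2]{DLW}, there are arbitrarily large $m$ and finite covers $M'$ in which every elevation of every JSJ torus $T$ corresponds to $m\,\pi_1T$. Then $m_{v'}=m$ and $d_{e'}=m^2$. The surface $\Sigma_v$ has fewer than $x_v$ boundary components, so $\Sigma_{v'}$ has fewer than $x_vD_{v'}/m^2=x_{v'}/m$. With $s=1-1/m$, this gives $s\,x_{v'}\le2g_{v'}-2$.

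On $M'$ take the reduction of size $1$ with $C_{e'}=1$ if both ends of $e'$ lie over $V_+$, and $C_{e'}=0$ otherwise. Put $\xi_{v'}=smy_v$ over $V_+$, and $\xi_{v'}=0$ elsewhere. By \eqref{cover}, $(A_C\xi)_{v'}$ equals $s\,x_{v'}$ over $V_+$ and vanishes elsewhere. Consequently
$$\ip{\xi}{A_C\xi}=s^2[M':M]\,\ip{y}{x_+}.$$
Proposition \ref{realize}, applied to $M'$, gives $\CSV(M)\ge4\pi^2s^2\ip{x_+}{H_+^{-1}x_+}$. Let $m\to\infty$.
\end{proof}

\subsection{Critical graph manifolds}
Suppose that a tidy manifold is the mapping torus of a product of nonzero powers of Dehn twists along disjoint, pairwise non-isotopic essential curves. Orient the Seifert fibers by the suspension flow. Then $f_w=f_v+b_es_e$, where $b_e$ is the twisting exponent, up to a sign that depends only on conventions. Thus
\begin{equation}\label{laplace}
k_v=\sum_{e\colon v\to w}\frac1{b_e},\qquad\ip{\xi}{\eu\xi}=\sum_e\frac{(\xi_v-\xi_w)^2}{b_e},
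\end{equation}
and the multitwist is one-handed exactly when all $b_e$ have the same sign.

\begin{lemma}\label{twist}
A critical tidy manifold is finitely covered by the mapping torus of a one-handed multitwist.
\end{lemma}

\begin{proof}
We may assume that $V=V_+$. By the Perron--Frobenius theorem, $H_+$ has a positive rational null vector $y$. Reversing $f_v$ and $\Sigma_v$ changes the signs of the $b_e$ at $v$ and preserves the charges. So, after passing if necessary to the double cover of the graph defined by the signs of the $b_e$, we may assume that all $b_e$ are positive. Then $\eu y=0$.

By \eqref{euler}, the classes $y_e$ extend over each $J_v$. The extension is represented by a closed $1$-form with rational periods, equal to $y_v\,dt$ plus a form pulled back from $\Sigma_v$, where $t$ is the fiber coordinate. These forms can be chosen linear near the tori. They then fit together to a nonsingular closed form on $M$ with rational periods. So $M$ fibers over the circle, and all Seifert fibers are positively transverse to the fibration.

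The monodromy is periodic on the part of the surface in each piece. Hence a finite cyclic cover is the mapping torus of a multitwist along the curves in which the surface meets the JSJ tori. By \eqref{cover}, the intersection numbers of this cover are all positive. So the multitwist is one-handed.
\end{proof}

\begin{proposition}\label{cubic}
If $M$ is finitely covered by the mapping torus of a one-handed multitwist, then $S_M(d)\asymp d^3$.
\end{proposition}

\begin{proof}
A suitable power of a one-handed multitwist lifts to a one-handed multitwist of any given finite cover of the surface. Hence every finite cover of its mapping torus is covered by another such mapping torus. By Lemma \ref{transfer}, we may therefore assume that $M$ is tidy and satisfies \eqref{laplace} with all $b_e>0$. Put $b=\max b_e$ and $X=\sum_vx_v$.

Let $M'$ have degree $d$, and let $\eta$ satisfy \eqref{MW}. By \eqref{Qform} and \eqref{laplace},
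$$Q(\eta)=\sum_{e'}\frac{d_{e'}}{b_e}(\eta_{v'}-\eta_{w'})^2.$$
Put $\Delta=\max\eta-\min\eta$. Constants lie in the kernel of $Q$, so \eqref{MW} gives
$$Q(\eta)=Q(\eta,\eta-\min\eta)\le dX\Delta.$$
The vertices where $\eta$ is largest and smallest are joined by a path of at most $d|V|$ edges. By Cauchy--Schwarz, $\Delta^2\le d|V|b\,Q(\eta)$. Together these give
$$\SV(M')\le4\pi^2|V|bX^2d^3.$$

For the lower bound, replace each $\Sigma_v$ by a connected double cover that is trivial over the boundary, and glue. This gives a double cover of $M$ in which every edge of the graph is doubled. Choose an edge, which is now nonseparating, and let $M_n$ be the $4n$-fold cyclic cover dual to its torus. The graph of $M_n$ consists of connected sheets $1,\dots,4n$, and each sheet is joined to the next by a single edge. Its Euler operator $\eu_n$ is again a Laplacian as in \eqref{laplace}, with weights $1/b_e\le1$.

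Pick one vertex in each sheet. Let $y$ be $+1$ at the chosen vertices of the first $2n$ sheets, $-1$ at the other chosen vertices, and $0$ elsewhere. The sum of $y$ is zero and the graph is connected, so $y=\eu_n\xi$ for some $\xi$. By Lemma \ref{central}, $\SV(M_n)\ge4\pi^2\ip{\xi}{\eu_n\xi}$.

Let $\varphi$ equal $\min(j-1,2n-j)$ on the sheet $j$ for $j\le2n$, and $0$ on the other sheets. Then $\ip{y}{\varphi}=n(n-1)$ and $\ip{\varphi}{\eu_n\varphi}\le2(n-1)$. For $n\ge2$, Cauchy--Schwarz gives
$$\ip{\xi}{\eu_n\xi}\ge\frac{\ip{y}{\varphi}^2}{\ip{\varphi}{\eu_n\varphi}}\ge\frac{n^2(n-1)}2.$$
Since $[M_n:M]=8n$, the proof is complete.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{csv}]
The definite case is Proposition \ref{linear}. In the other cases $S_M(d)/d$ is unbounded, by Lemma \ref{twist} and Propositions \ref{cubic} and \ref{exp}.
\end{proof}

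\begin{proof}[Proof of Theorem \ref{seif}]
Case (1) is Theorem \ref{basic}(2).

In case (2) we have $0<\CSV(M)<\infty$. This follows from Theorem \ref{basic}(2) if $M$ is geometric. Otherwise it follows from Theorem \ref{neumann} and Proposition \ref{linear}, applied to a tidy cover. So $S_M(d)=O(d)$. Some finite cover has positive Seifert volume and positive first Betti number, and its cyclic covers give the linear lower bound.

Case (3) is Proposition \ref{cubic}.

In case (4) the upper bound is Proposition \ref{upper}. If $\|M\|=0$, then $M$ is a non-geometric graph manifold. A tidy cover of $M$ is not definite, by Theorem \ref{neumann}, and not critical, by Lemma \ref{twist}. So Proposition \ref{exp} and Lemma \ref{transfer} give the lower bound.

Suppose that $\|M\|>0$. Sun's theorem \cite[Theorem 1.2]{Su} states that, for every closed oriented $3$-manifold $N$, some finite cover of $M$ admits a map of degree one to $N$. Let $\Sigma$ have genus $2$ and one boundary component. Form $N$ from two copies of $\Sigma\times S^1$ by a gluing that exchanges the fiber and $\partial\Sigma$. This manifold is tidy and has zero charges, so it is supercritical. Proposition \ref{exp} and Lemma \ref{transfer} again give the lower bound.

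Finally, a connected sum maps with degree one to each summand, so it grows at least as fast as each of them. The matching upper bound follows from Proposition \ref{upper} in the exponential case. In the other cases it follows from the subadditivity of $\SV$ and the superadditivity of $d$ and $d^3$.
\end{proof}

\section{Conclusions}

The two volumes record different information in finite covers. The hyperbolic volume recovers exactly the simplicial volume. The Seifert volume of a non-geometric graph manifold detects virtually embedded surfaces, and its growth singles out the mapping tori of one-handed multitwists.

Our results have two limitations. In the cubic and exponential cases we determine only the order of growth of $S_M$ and $\log S_M$, and the covers giving the exponential lower bound need not be regular. The estimate in Theorem \ref{hyp} is proved only for regular covers. This leaves the following problems.

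\begin{problem}
In case (4) of Theorem \ref{seif}, does $d^{-1}\log S_M(d)$ converge? How fast can the Seifert volume grow in regular covers?
\end{problem}

\begin{problem}
Does $\HV(M_i)/[M_i:M]$ converge to $\mu_3\|M\|$ for every sequence of finite covers $M_i$, regular or not, whose systoles tend to infinity?
\end{problem}

\end{document}
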